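\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\bN}{\mathbb N}
\newcommand{\bC}{\mathbb C}
\newcommand{\abws}{\bar{\mathcal A}^{w*}}
\newcommand{\nm}[1]{\left\Vert #1\right\Vert}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[A topologically simple radical operator algebra]{A radical operator algebra with semisimple bidual can be topologically simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C.~J.~Read, correcting a claim of Gulick, constructed a radical operator algebra whose bidual is semisimple. His algebra has many closed ideals. We construct a radical operator algebra with semisimple bidual which has no closed two-sided ideals other than zero and itself. In particular, topologically simple radical Banach algebras exist, which answers Question 2.2.A of Dales's book \emph{Banach algebras and automatic continuity}. We also obtain a radical operator algebra with semisimple bidual and a contractive approximate identity.
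\end{abstract}

\maketitle

\section{Introduction}

Gulick \cite[Theorem 4.6]{G} asserted that $A\cap\rad A^{**}=\rad A$ for every Banach algebra $A$. Read \cite{R2} refuted this by constructing a radical operator algebra whose bidual is semisimple. The points of Read's algebra are separated by finite-dimensional nilpotent quotients, so it has many closed ideals. We show that one can do without closed ideals altogether. A Banach algebra is \emph{topologically simple} if its product is not zero and its only closed two-sided ideals are zero and itself.

\begin{thm}\label{main}
There is a radical operator algebra $\cJ$ on a separable Hilbert space such that $\cJ$ is topologically simple and $\cJ^{**}$ is semisimple. Moreover, $\cJ^*$ is separable.
\end{thm}

Even with no condition on the bidual, and even among general Banach algebras, the existence of a topologically simple radical algebra is a long-standing problem. It is \cite[Question 2.2.A]{D}, it is recorded as open in \cite{TW}, and we know of no earlier solution. A short further argument strengthens Read's theorem in another direction.

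\begin{thm}\label{unital}
There is a separable radical operator algebra with a contractive approximate identity whose bidual is semisimple.
\end{thm}

Scalars are complex, ideals are two-sided, and an operator algebra is a norm-closed subalgebra $A$ of some $B(H)$. The two Arens products on $A^{**}$ agree, and identify it with the weak-* closure of $A$ in the von Neumann algebra $B(H)^{**}$ \cite[Section 2.5]{BL}. We write $\theta:B(H)^{**}\to B(H)$ for the canonical projection, which is a contractive, weak-* continuous homomorphism.

We use these standard facts about a Banach algebra $B$ \cite{D}. Its radical is a closed ideal, consists of quasinilpotent elements, and contains every nilpotent ideal. An element $a$ belongs to it if and only if $ab$ is quasinilpotent for all $b\in B$. For a closed ideal $I$ we have $\rad I=I\cap\rad B$, and $B$ is radical if both $I$ and $B/I$ are.

Here is the idea of the construction. As in \cite{R2}, the generators are weighted shifts along the marked edges of a graph. Beside an edge marked $c$ we put a detour, consisting of an edge marked $y$, a subgraph, and an edge marked $x$. If $a$ does not involve $x$ or $y$, then $xay$ acts along the original edge as $\phi(a)c$, where $\phi(a)$ is the matrix coefficient of $a$ across the subgraph. This pushes $c$ towards the ideal generated by $a$. We cannot put the detour beside every edge marked $c$, since $xcy=c\ne0$ is impossible in a radical algebra. So we omit it at certain edges of small weight. The rule for omitting detours is \eqref{child} below. It makes the algebra radical (Section 3), but leaves enough detours to put $c$ in every nonzero closed ideal (Section 4). Sections 5 and 6 deal with the bidual, and Section 7 completes both proofs.

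\section{The main construction}

\begin{defn}
Our \emph{letters} are the \emph{plain letters} $r_k$ ($k\in\bN_0$) and the \emph{brackets} $x_N,y_N$ ($N\in\bN$). The subscript of a letter is its \emph{index}. We write $c=r_0$.

A \emph{row} is a finite nonempty sequence $\beta$ of plain letters, and $|\beta|$ is its length. A \emph{profile} is a bounded nondecreasing function $f:\bN\to\bN_0$. A \emph{pattern} is a triple $\nu=(\beta,f,q)$, where $\beta$ is a row, $f$ is a profile, and the \emph{size} $q\in\bN$ is at least as large as $|\beta|$, as $\max f$, and as every index occurring in $\beta$. A pattern is a \emph{test} if $f(q)=\max f\ge1$.
\end{defn}

There are countably many patterns. Fix a sequence of tests
\[
t_N=(\gamma_N,g_N,p_N)\qquad(N\in\bN)
\]
in which every test occurs infinitely often, and such that $p_N\le N$. (Take any sequence with the first property, and replace the terms violating the second by a test of size $1$.) Put $l_N=\max g_N$, so that $g_N(n)=l_N$ for all $n\ge p_N$.

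\begin{defn}
We say that $N\in\bN$ is \emph{open} for the pattern $\nu=(\beta,f,q)$ if $f(N)<l_N$. In that case we define the pattern $\nu^N=(\gamma_N,f^N,\max(q,p_N))$, where
\begin{equation}\label{child}
f^N(n)=\begin{cases}
g_N(n),&\text{if }n\le N;\\
\max(f(n),l_N),&\text{if }n>N.
\end{cases}
\end{equation}
We also define the integer
\[
h(\nu)=\sum_{n=1}^q\,(q-f(n))(q+1)^{n-1},\qquad 0\le h(\nu)<(q+1)^q .
\]
\end{defn}

\begin{lemma}\label{rank}
If $\nu$ has size $q$, $N$ is open for $\nu$, and $p_N\le q$, then $\nu^N$ has size $q$ and $h(\nu^N)<h(\nu)$.
\end{lemma}

\begin{proof}
Put $m=\min(N,q)$. Then $p_N\le m\le N$, so $f^N(m)=l_N>f(N)\ge f(m)$. If $m<n\le q$, then $n>N$, so $f^N(n)\ge f(n)$. Hence
\[
h(\nu)-h(\nu^N)\ge(q+1)^{m-1}-q\sum_{n=1}^{m-1}(q+1)^{n-1}=1.\qedhere
\]
\end{proof}

\begin{defn}
A \emph{cell} of pattern $\nu=(\beta,f,q)$ is a directed path with $|\beta|$ edges, marked in order with the letters of $\beta$. We build a directed graph $G(\nu)$, starting from one such cell, the \emph{top cell}. Whenever a cell of pattern $\mu$ has been drawn, we do the following for each of its edges $\xi\to\eta$ marked $c$, and each $N$ open for $\mu$. We draw a new cell of pattern $\mu^N$, an edge marked $y_N$ from $\xi$ to the first vertex of the new cell, and an edge marked $x_N$ from its last vertex to $\eta$. The new cell is a \emph{child} of the old one, \emph{attached with index $N$}. The graph $G(\nu)$ is the union of all the generations. The first and last vertices of its top cell are its \emph{entrance} and \emph{exit}.

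The graph $G$ consists of disjoint copies $G_i(\nu)$ of $G(\nu)$, for all patterns $\nu$ and all $i\in\bN_0$, with some further edges. We call $G_i(\nu)$ a \emph{block}, and $i$ its \emph{number}. For $\nu$ of size $q$ and $i\ge1$, we add an edge marked $r_{q+i}$, called a \emph{link}, from the exit of $G_i(\nu)$ to the entrance of $G_{i+1}(\nu)$.

Let $X$ be the countable set of vertices of $G$. Let $X_Q$ be the set of vertices lying in cells whose pattern has size at most $Q$.
\end{defn}

Note that no link is marked $c$, that no link meets $G_0(\nu)$, and that a cell of pattern $\mu$ forms, with its descendants, a copy of $G(\mu)$. A directed path which leaves a block never returns to it.

\begin{lemma}\label{graph}
\textup{(a)} At most one edge with a given mark enters any vertex, and at most one leaves it. Also, at most one plain edge enters it, and at most one leaves it.

\textup{(b)} $G$ has no directed cycles. Each vertex of a block lies on a directed path from the entrance to the exit.

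\textup{(c)} For each $Q$ there is a number $D_Q$ such that every cell of size at most $Q$ has at most $D_Q$ ancestors, and every directed path within a block contains at most $D_Q$ vertices of $X_Q$.

\textup{(d)} As a marked graph, $G(\beta,f,q)$ does not depend on $q$. The part of it reached from the top cell by attachments of index at most $M$ depends only on $\beta$ and $f|_{[1,M]}$.
\end{lemma}

\begin{proof}
Part (a) is immediate. Part (b) follows by induction on the generation, since each child lies on a new path parallel to an existing edge.

For (c), sizes do not decrease from parent to child, and by Lemma \ref{rank} the function $h$ strictly decreases whenever the size stays the same. So a cell of size at most $Q$ has at most $d=\sum_{q\le Q}(q+1)^q$ ancestors. Next, a directed path cannot meet the families of two different children attached to the same edge $\xi\to\eta$, for it would have to pass through $\eta$ and then $\xi$. So it meets the families of at most $Q$ children of any cell of size at most $Q$. A directed path within a block therefore meets at most $1+Q+\dots+Q^d$ cells of size at most $Q$, and each has at most $Q+1$ vertices.

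For (d), observe that $f(N)$ decides whether $N$ is open, and that $f|_{[1,M]}$ determines $f^N|_{[1,M]}$.
\end{proof}

For a pattern $\nu$ of size $q$, put $s(\nu)=2^{-(q+1)^{h(\nu)+1}}$. Then
\begin{equation}\label{sbounds}
s_q\le s(\nu)\le2^{-q},\qquad\text{where }s_q=2^{-(q+1)^{(q+1)^q}} .
\end{equation}
Give the weight $s(\nu)$ to each edge of a cell of pattern $\nu$, and to each link between blocks $G_i(\nu)$. When a child is attached with index $N$ to a cell of pattern $\nu$, give both bracket edges the weight
\[
\omega(\nu,N)=\bigl(s(\nu)\,s(\nu^N)^{-|\gamma_N|}\bigr)^{1/2}.
\]
The product of the weights along the path through the child is then $s(\nu)$, which is the weight of the parallel edge. Hence we can define $W:X\to(0,\infty)$, one generation at a time, so that every edge $\xi\to\eta$ has weight $W(\eta)/W(\xi)$.

\begin{defn}
Let $\cH$ be the Hilbert space with orthogonal basis $X$ and $\nm\xi=W(\xi)$. A letter $b$ acts on the basis by $b\xi=\eta$ if there is an edge $\xi\to\eta$ marked $b$, and by $b\xi=0$ if no edge marked $b$ leaves $\xi$. Let $P_Q$ be the orthogonal projection onto the closed span of $X_Q$.
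\end{defn}

By Lemma \ref{graph}(a), the norm of a letter is the supremum of the weights of the edges that it marks.

\begin{lemma}\label{norms}
\textup{(a)} If $|\zeta_k|\le1$ for all $k$, then $\sum_k\zeta_kr_k$ converges strongly, and all its partial sums have norm at most $1$.

\textup{(b)} $\nm{x_N},\nm{y_N}\le s_p^{-p/2}$, where $p=p_N$. This bound depends only on the test $t_N$.

\textup{(c)} For every letter $b$, $\nm{b(1-P_Q)}\to0$ as $Q\to\infty$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{graph}(a) and \eqref{sbounds}. Let $\nu$ have size $q$, and let $N$ be open for $\nu$. If $q<p$, then $\nu^N$ has size $p$, so $\omega(\nu,N)^2\le s_p^{-p}$. If $q\ge p$, then Lemma \ref{rank} gives $s(\nu)\le s(\nu^N)^{q+1}$. Since $|\gamma_N|\le q$, we get
\begin{equation}\label{small}
\omega(\nu,N)^2\le s(\nu^N)\le2^{-q}.
\end{equation}
This proves (b). For plain letters, (c) follows from \eqref{sbounds}. If $Q\ge p_N$ and a bracket edge of index $N$ starts outside $X_Q$, then the parent cell has size $q>Q$. So (c) for brackets follows from \eqref{small}.
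\end{proof}

\begin{defn}
Let $\cA$ be the norm-closed, non-unital algebra generated by the letters, and let $\abws$ be its weak-* closure in $B(\cH)$. Let $\cJ$ be the closed ideal of $\cA$ generated by $c$. A \emph{word} is a finite product of letters, the empty word being $1$.

For $T\in B(\cH)$ and $\xi,\eta\in X$, write $T_{\eta\xi}$ for the coefficient of $\eta$ in $T\xi$. Call $T$ \emph{triangular} if $T_{\eta\xi}\ne0$ only when there is a directed path, possibly of length zero, from $\xi$ to $\eta$. For a row $\beta$, a profile $f$ and $T\in\abws$, put
\[
\phi_{\beta,f}(T)=T_{\eta\xi},
\]
where $\xi$ is the entrance and $\eta$ the exit of a block $G_i(\beta,f,q)$.
\end{defn}

The triangular operators form a weak-* closed algebra containing $\cA$. For a word $w$, the number $w_{\eta\xi}$ is $1$ if $w\xi=\eta$, and $0$ otherwise. By Lemma \ref{graph}(d), $\phi_{\beta,f}$ is independent of $i$ and $q$ on words, and hence on $\abws$. Since $W(\eta)/W(\xi)=s(\beta,f,q)^{|\beta|}$, we have
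\begin{equation}\label{phinorm}
\nm{\phi_{\beta,f}}\le s_q^{-q}\quad\text{whenever $(\beta,f,q)$ is a pattern.}
\end{equation}
Lemma \ref{graph}(d) also shows that, for a word $w$ whose letters have index at most $M$,
\begin{equation}\label{local}
\phi_{\beta,f}(w)=\phi_{\beta,g}(w)\quad\text{whenever $f=g$ on $[1,M]$.}
\end{equation}

\begin{lemma}\label{detect}
If $0\ne T\in\abws$, there are words $u,v$, a row $\beta$ and a profile $f$ such that $\phi_{\beta,f}(uTv)\ne0$.
\end{lemma}

\begin{proof}
Choose $\xi,\eta$ with $T_{\eta\xi}\ne0$. We claim that they may be taken in the same block. If they lie in different blocks, these are $G_i(\beta,f,q)$ and $G_j(\beta,f,q)$ with $1\le i<j$. The blocks numbered $i,\dots,j$, with the links between them, form a marked graph isomorphic to $G_0(\beta',f,q')$, where $\beta'$ is the concatenation
\[
\beta,\ r_{q+i},\ \beta,\ r_{q+i+1},\ \dots,\ r_{q+j-1},\ \beta
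\]
and $q'$ is large. No directed path leaves either graph and returns to it. So if $\xi',\eta'$ correspond to $\xi,\eta$, then $a_{\eta'\xi'}=a_{\eta\xi}$ for all words $a$, and hence for all $a\in\abws$. This proves the claim.

Now choose a word $v$ carrying the entrance of the block to $\xi$, and a word $u$ carrying $\eta$ to the exit. By Lemma \ref{graph}(a), $u$ carries no other vertex to the exit. So the coefficient of $uTv$ from entrance to exit is $T_{\eta\xi}$.
\end{proof}

\section{$\cA$ is radical.}

For $T\in B(\cH)$, let $\Delta T$ be the direct sum of the compressions of $T$ to the blocks. The map $\Delta$ is contractive, and it is multiplicative on triangular operators. Let $E_K$ be the projection onto the closed span of the blocks with number at least $K$. Then $E_0=1$, and $TE_K=E_KTE_K$ for triangular $T$.

\begin{thm}\label{radical}
Every element of $\cA$ is quasinilpotent. Hence $\cA$ and $\cJ$ are radical.
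\end{thm}

\begin{proof}
Let $\cT$ be the norm-closed unital algebra generated by $\cA$ and the projections $P_Q$. Its elements are triangular. We claim that
\begin{equation}\label{far}
\nm{(T-\Delta T)E_K}\to0\quad\text{as }K\to\infty\qquad(T\in\cT).
\end{equation}
A link marked $r_k$ starts in a block with number less than $k$, so $(r_k-\Delta r_k)E_K=0$ for $K\ge k$. The other generators of $\cT$ are fixed by $\Delta$. Property \eqref{far} is preserved by linear combinations and norm limits. It is preserved by products because
\[
(ST-\Delta(ST))E_K=(S-\Delta S)E_K\,TE_K+(\Delta S)(T-\Delta T)E_K .
\]
This proves the claim.

Suppose that $S\in\cT$ and $\Delta S=0$. Then $SE_K=E_{K+1}SE_K$, so
\[
\nm{S^n}\le\prod_{K=0}^{n-1}\nm{SE_K}.
\]
The factors tend to zero by \eqref{far}, so $S$ is quasinilpotent.

Now let $b$ be a letter, $Q\in\bN$, $T\in\cT$, and put $S=(bP_QT)^n$ with $n>D_Q$. If $S_{\eta\xi}\ne0$, then expanding the matrix product gives a directed path from $\xi$ to $\eta$ on which $n$ edges marked $b$ start in $X_Q$. By Lemma \ref{graph}(b) and (c), this path cannot lie within a block. Thus $\Delta S=0$, and so $bP_QT$ is quasinilpotent. As $T$ was arbitrary, $bP_Q\in\rad\cT$. By Lemma \ref{norms}(c), $b\in\rad\cT$. Therefore $\cA\subset\rad\cT$.
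\end{proof}

\section{Every nonzero closed ideal of $\cA$ contains $\cJ$.}

Define an operator $d_N$ by $d_N\xi=c\xi$ if $N$ is open for the pattern of the cell containing $\xi$, and $d_N\xi=0$ otherwise.

\begin{lemma}\label{bracket}
\textup{(a)} $\nm{c-d_N}\le2^{-l_N}$.

\textup{(b)} If $w$ is a nonempty word whose letters have index less than $N$, then
\[
x_Nwy_N=\phi_{\gamma_N,g_N}(w)\,d_N .
\]
\end{lemma}

\begin{proof}
If $N$ is not open for $\nu=(\beta,f,q)$, then $q\ge f(N)\ge l_N$. So $s(\nu)\le2^{-l_N}$, which gives (a).

For (b), fix a vertex $\xi$, in a cell of pattern $\nu=(\beta,f,q)$. If $d_N\xi=0$, then $y_N\xi=0$, and both sides vanish at $\xi$. Otherwise $y_N\xi$ is the first vertex of a child $C$, which forms with its descendants a copy of $G(\nu^N)$. The only edge leaving this copy is marked $x_N$. So the path which $w$ traces from $y_N\xi$, if it exists, stays in the copy. It ends in $C$ or in a descendant attached with index less than $N$. Of the vertices in those cells, only the last vertex of $C$ has an outgoing edge marked $x_N$, and this edge leads to $c\xi$. Hence
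\[
x_Nwy_N\xi=\phi_{\gamma_N,f^N}(w)\,c\xi .
\]
Since $f^N=g_N$ on $[1,N]$, the result follows from \eqref{local}.
\end{proof}

\begin{thm}\label{heart}
Every nonzero closed ideal $I$ of $\cA$ contains $c$.
\end{thm}

\begin{proof}
By Lemma \ref{detect}, there are $a\in I$, a row $\beta$ and a profile $f$ with $\phi_{\beta,f}(a)\ne0$. Fix any integer $l>\max f$, and then $q\ge l$ such that $(\beta,f,q)$ is a pattern.

Let $f_n$ be the profile which equals $f$ on $[1,n]$ and equals $l$ thereafter. Each $(\beta,f_n,q)$ is a pattern, so the functionals $\phi_{\beta,f_n}$ are uniformly bounded, by \eqref{phinorm}. By \eqref{local} they converge to $\phi_{\beta,f}$ on each word, and hence on all of $\cA$. Choose $n$ such that $g=f_n$ satisfies $\phi_{\beta,g}(a)\ne0$, and rescale $a$ so that $\phi_{\beta,g}(a)=1$.

The pattern $t=(\beta,g,\max(q,n+1))$ is a test. For the infinitely many $N$ with $t_N=t$, we have $l_N=l$. For these $N$, consider the linear maps
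\[
\cA\to B(\cH),\qquad b\mapsto x_Nby_N-\phi_{\beta,g}(b)\,d_N .
\]
They are uniformly bounded by Lemma \ref{norms}(b), and by Lemma \ref{bracket}(b) they vanish on any given word once $N$ is large. So they tend to zero pointwise on $\cA$. In particular $\nm{x_Nay_N-d_N}\to0$. Since $x_Nay_N\in I$, Lemma \ref{bracket}(a) shows that the distance from $c$ to $I$ is at most $2^{-l}$. As $l$ can be arbitrarily large, $c\in I$.
\end{proof}

\section{$\abws$ is semisimple.}

We follow \cite{R2} in interleaving a given operator with infinitely many different generators, which for us are the marks on the links. These letters also act inside the blocks, and we control the resulting extra terms by a gliding hump.

\begin{thm}\label{wstar}
Let $0\ne T\in\abws$. There are words $u,v$, and a strong limit $S$ of a sequence in the unit ball of $\cA$, such that $SuTv$ is not quasinilpotent. In particular, $\abws$ is semisimple.
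\end{thm}

\begin{proof}
By Lemma \ref{detect}, after replacing $T$ by a multiple of some $uTv$, we may suppose that $\phi_{\beta,f}(T)=1$. Fix a pattern $\nu=(\beta,f,q)$. For $i\ge1$ let $\xi_i$ be the entrance of $G_i(\nu)$, and let $e_i=\xi_i/W(\xi_i)$. Put
\[
\kappa=s(\nu)^{|\beta|+1}=W(\xi_{i+1})/W(\xi_i).
\]
For $K,m\in\bN$, define
\[
R_{K,m}=\sum_{i=K}^{K+m-1}r_{q+i},\qquad L_{K,m}=R_{K,m}-\Delta R_{K,m}.
\]
A cell containing the letter $r_k$ has size at least $k$, so $\nm{\Delta R_{K,m}}\le2^{-K}$.

The operator $L=L_{K,m}$ carries the exit of $G_i(\nu)$ to $\xi_{i+1}$ for $K\le i<K+m$, and it annihilates all other vertices of the blocks $G_i(\nu)$. For such $i$, the vector $LT\xi_i$ is therefore $\xi_{i+1}$ plus a vector supported on blocks with number greater than $i+1$. Also $LT$ always raises the block number. It follows that $\sprod{(LT)^me_K}{e_{K+m}}=\kappa^m$. Hence, for each fixed $m$,
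\begin{equation}\label{lead}
\sprod{(R_{K,m}T)^me_K}{e_{K+m}}\to\kappa^m\quad\text{as }K\to\infty .
\end{equation}

Starting with $K_0=0$ and $S_0=0$, we choose inductively $K_m>K_{m-1}+m$ and scalars $\zeta_m$ of modulus one, so that $S_m=S_{m-1}+\zeta_mR_{K_m,m}$ satisfies
\begin{equation}\label{hump}
\bigl|\sprod{(S_mT)^je_{K_j}}{e_{K_j+j}}\bigr|>(\kappa/2)^j\qquad(1\le j\le m).
\end{equation}
Suppose this has been done up to $m-1$. For $j<m$, the left side of \eqref{hump} depends only on the compressions of $S_m$ and $T$ to the blocks $G_i(\nu)$ with $1\le i<K_m$, because compression to these blocks is multiplicative on triangular operators. The compression of $L_{K_m,m}$ is zero, so that of $S_m-S_{m-1}$ has norm at most $2^{-K_m}$. Thus the inequalities with $j<m$ persist for all large $K_m$, whatever $\zeta_m$ may be.

For $j=m$, the inner product in \eqref{hump} is a polynomial in $\zeta_m$, in which the coefficient of $\zeta_m^m$ is the left side of \eqref{lead} with $K=K_m$. Choose $K_m$ so large that this coefficient also has modulus greater than $(\kappa/2)^m$. By Cauchy's estimate, there is a $\zeta_m$ on the unit circle for which \eqref{hump} holds. This completes the induction.

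The sums $R_{K_m,m}$ involve disjoint sets of letters. By Lemma \ref{norms}(a), the $S_m$ lie in the unit ball of $\cA$ and converge strongly to an operator $S$. Letting $m\to\infty$ in \eqref{hump} gives $\nm{(ST)^j}\ge(\kappa/2)^j$ for every $j$.
\end{proof}

\section{$\cA^{**}$ is semisimple.}

The remaining task is to show that $\theta$ is injective on $\cA^{**}$. The point is that whatever can be seen in $G$ ``at infinity'', at bounded size, can already be seen at some vertex.

\begin{defn}
Let $G^{(M)}$ be the graph with vertex set $X$ and with those edges of $G$ whose marks have index at most $M$. Write $\xi\sim_M\eta$ if there is an isomorphism of marked directed graphs from the connected component of $\xi$ in $G^{(M)}$ onto that of $\eta$, taking $\xi$ to $\eta$.
\end{defn}

These are equivalence relations, and $\sim_{M+1}$ refines $\sim_M$.

\begin{lemma}\label{classes}
\textup{(a)} Distinct vertices in the same component of $G^{(M)}$ are not $\sim_M$-equivalent.

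\textup{(b)} Every sequence in $X_Q$ has a subsequence $(\xi_n)$ for which there is a vertex $\xi$ with the following property: for each $M$, we have $\xi_n\sim_M\xi$ for all large $n$.
\end{lemma}

\begin{proof}
(a) If a cell is attached with index $N\le M$, then all its edges belong to $G^{(M)}$, since their indices are at most $p_N\le N$. So does the edge marked $c$ to which it is attached. A component of $G^{(M)}$ thus has the following form. It contains a maximal directed path of plain edges of $G^{(M)}$, possibly a single vertex, which lies either in top cells and links or in one cell attached with index greater than $M$. The rest of the component is obtained from this path by repeated attachments of index at most $M$.

The path has a first vertex, and every vertex of the component can be reached from it by a directed path in $G^{(M)}$. It is therefore the only vertex of the component with no incoming edge. An automorphism of the marked component must fix it, and then fixes every vertex by Lemma \ref{graph}(a).

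(b) For a vertex of $X_Q$, let $C_0,\dots,C_d$ be the line of descent from the top cell of its block to its own cell. Let $N_1,\dots,N_d$ be the indices of attachment, and let $i$ be the number of the block. By Lemma \ref{graph}(c), $d\le D_Q$. We can pass to a subsequence along which:
\begin{itemize}
\item $d$, the rows and sizes of the $C_j$, the positions of the edges of attachment, and the position of the vertex in $C_d$ are constant;
\item the profile of each $C_j$ converges pointwise;
\item each of $i,N_1,\dots,N_d$ is constant or tends to infinity.
\end{itemize}
Let $j$ be the largest suffix with $N_j\to\infty$, or $j=0$ if there is none. Let $\nu=(\beta,f,q)$ be the pattern with the row and size of $C_j$, and with the limit of its profiles. Put $i'=i$ if $j=0$ and $i$ is constant, and put $i'=0$ otherwise.

Fix $M$ at least as large as the constants $N_{j+1},\dots,N_d$. For large $n$, the profile of $C_j$ agrees with $f$ on $[1,M]$. By Lemma \ref{graph}(d), the part of $G$ reached from $C_j$ by attachments of index at most $M$ is then isomorphic to the corresponding part of $G_{i'}(\nu)$. Let $\xi$ be the image of $\xi_n$. It is specified by the constant positions and indices, so it depends on neither $n$ nor $M$.

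If $j>0$ or $i\to\infty$, then for large $n$ no edge of $G^{(M)}$ joins the part in question to the rest of $G$. The same is true in $G_0(\nu)$, so $\xi_n\sim_M\xi$. In the remaining case, the isomorphism extends over the blocks of all other numbers and the links between them, whose marks depend only on $q$ and the block number. Again $\xi_n\sim_M\xi$.
\end{proof}

\begin{thm}\label{faithful}
The homomorphism $\theta$ is injective on $\cA^{**}$.
\end{thm}

\begin{proof}
Let $P(\xi,M)\in B(\cH)$ be the projection onto the closed span of the $\sim_M$-class of $\xi$. These projections decrease with $M$. Let $z_\xi$ be their infimum \emph{in $B(\cH)^{**}$}. If $\xi\sim_M\eta$ for all $M$, then $z_\xi=z_\eta$; otherwise $z_\xi z_\eta=0$. Put $z=\sup_\xi z_\xi$.

We first show that $P_Q\le z$ for each $Q$. Let $\psi$ be a normal state of $B(\cH)^{**}$ with $\psi(z)=0$, and let $\varepsilon>0$. Enumerate $X$ as $\eta_1,\eta_2,\dots$, and choose $M_k$ with $\psi(P(\eta_k,M_k))<2^{-k}\varepsilon$. Let $U_k$ be the $\sim_{M_k}$-class of $\eta_k$. Finitely many of the $U_k$ cover $X_Q$. Otherwise we could choose $\xi_n\in X_Q\setminus(U_1\cup\dots\cup U_n)$ for every $n$, and by Lemma \ref{classes}(b) a subsequence would eventually lie in a single $U_k$, which is absurd. Hence $\psi(P_Q)<\varepsilon$. So $\psi(P_Q)=0$ for every such $\psi$, and $P_Q\le z$.

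By Lemma \ref{norms}(c), $aP_Q\to a$ in norm for each $a\in\cA$. Thus $a=az$, and by weak-* continuity
\begin{equation}\label{support}
\tau=\tau z\qquad(\tau\in\cA^{**}).
\end{equation}

Now fix $\xi\in X$, and let $Y$ be the set of vertices which can be reached from $\xi$. Any two of them lie in the same component of $G^{(M)}$ for large $M$. By Lemma \ref{classes}(a), the projections $z_\eta$ ($\eta\in Y$) are mutually orthogonal. For each $\eta\in Y$ choose a word $w_\eta$ with $w_\eta\xi=\eta$, and put $v_\eta=w_\eta z_\xi$.

Let $w$ be a word. By the definition of $\sim_M$, the following holds for all large $M$. If $w\xi=0$, then $wP(\xi,M)=0$. If $w\xi=\eta$, then
\[
wP(\xi,M)=w_\eta P(\xi,M)=P(\eta,M)\,w_\eta P(\xi,M).
\]
Multiply on the right by $z_\xi$ and let $M\to\infty$. We find that $wz_\xi=0$ in the first case, and $wz_\xi=v_\eta=z_\eta v_\eta$ in the second. Consequently the identities
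\[
\tau z_\xi=\Bigl(\sum_{\eta\in Y}z_\eta\Bigr)\tau z_\xi,
\qquad
z_\eta\tau z_\xi=\theta(\tau)_{\eta\xi}\,v_\eta\quad(\eta\in Y)
\]
hold when $\tau$ is a word. They are linear and weak-* continuous in $\tau$, so they hold for all $\tau\in\cA^{**}$. If $\theta(\tau)=0$, they give $\tau z_\xi=0$ for every $\xi$. Then $\tau=0$ by \eqref{support}.
\end{proof}

\begin{thm}\label{semisimple}
$\cA^{**}$ is semisimple, and $\cA^*$ is separable.
\end{thm}

\begin{proof}
Let $0\ne\tau\in\cA^{**}$. Then $T=\theta(\tau)$ is a nonzero element of $\abws$. Take $u,v,S$ as in Theorem \ref{wstar}. Let $\sigma\in\cA^{**}$ be a weak-* cluster point of the bounded sequence converging to $S$, so that $\theta(\sigma)=S$. Then $\theta(\sigma u\tau v)=SuTv$, so $\sigma u\tau v$ is not quasinilpotent. Hence $\tau\notin\rad\cA^{**}$.

By Theorem \ref{faithful}, the countably many functionals $a\mapsto a_{\eta\xi}$ separate the points of $\cA^{**}$. By the Hahn--Banach theorem, their span is dense in $\cA^*$.
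\end{proof}

\section{The two examples.}

\begin{proof}[Proof of Theorem \ref{main}]
The algebra $\cJ$ is nonzero, and it is radical by Theorem \ref{radical}. Its bidual is its weak-* closure in $\cA^{**}$, which is an ideal there. So $\cJ^{**}$ is semisimple by Theorem \ref{semisimple}. Its dual is a quotient of $\cA^*$, and so is separable.

Let $0\ne a\in\cJ$. If $\cJ a\cJ=0$, then $\cJ^{**}a\cJ^{**}=0$ by separate weak-* continuity of the product. The ideal of $\cJ^{**}$ generated by $a$ would then have cube zero, contradicting semisimplicity. So the product of $\cJ$ is not zero, and the closed span of $\cJ a\cJ$ is a nonzero closed ideal of $\cA$. By Theorem \ref{heart}, this span is $\cJ$. Thus every closed ideal of $\cJ$ containing $a$ equals $\cJ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unital}]
Let $\cK$ be the algebra of compact operators on $L^2[0,1]$, with matrix units $e_{ij}$. Let $V\in\cK$ be the Volterra operator. It is quasinilpotent, $V+V^*\ge0$, and both $V$ and $V^*$ have dense range. Let $\cD$ be the closed subalgebra of the spatial tensor product $B(\cH)\otimes\cK$ generated by $\cJ\otimes\cK$ and $1\otimes V$. It is separable, and the matrix entries $d_{ij}$ of any $d\in\cD$ lie in $\bC1+\cJ$.

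The operators $u_n=nV(1+nV)^{-1}$ lie in the closed algebra generated by $V$. Since
\[
\nm{(1+nV)\zeta}^2\ge\nm\zeta^2+n^2\nm{V\zeta}^2\qquad(\zeta\in L^2[0,1]),
\]
they are contractions. Since $(1-u_n)V=V(1-u_n)=u_n/n$, both $u_n$ and $u_n^*$ tend strongly to $1$. So $(1\otimes u_n)$ is a contractive approximate identity for $B(\cH)\otimes\cK$, and it lies in $\cD$.

For $a\in\cJ$ and $d\in\cD$, we have
\[
((a\otimes e_{ij})d)^n=((ad_{ji})^{n-1}a\otimes e_{ij})\,d ,
\]
and $ad_{ji}\in\cJ$ is quasinilpotent. Hence the closed ideal $\cJ\otimes\cK$ lies in $\rad\cD$. The quotient by this ideal is commutative and generated by a quasinilpotent element. So $\cD$ is radical.

Finally, let $\tau\in\rad\cD^{**}$. Its entries $\tau_{ij}$ lie in $\bC1+\cJ^{**}$. They determine $\tau$, because the projections $1\otimes\sum_{i\le n}e_{ii}$ increase to the identity of $(B(\cH)\otimes\cK)^{**}$. For $b,b'\in\cJ^{**}$, the element
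\[
b\tau_{ij}b'\otimes e_{11}=(b\otimes e_{1i})\,\tau\,(b'\otimes e_{j1})
\]
is quasinilpotent. As $\cJ^{**}$ is semisimple, $b\tau_{ij}=0$ for all $b\in\cJ^{**}$. Write $\tau_{ij}=\lambda1+\rho$ with $\rho\in\cJ^{**}$. Taking $b=c$ gives $c\,\theta(\rho)=-\lambda c$. Comparing coefficients along an edge $\xi\to\eta$ marked $c$, we get $-\lambda=\theta(\rho)_{\xi\xi}$, which is zero because $G$ has no directed cycles. Now $\cJ^{**}\rho=0$, so $\rho=0$ by semisimplicity. Hence $\tau=0$.
\end{proof}

\section{Relation to earlier work.}

The closest earlier result is Read's theorem \cite{R2}, and several of our devices come from its proof. These are the use of shifts along the marked edges of a weighted graph, the interleaving of infinitely many generators, the comparison of components after edges of high index have been deleted, and the plan of treating the weak-* closure before proving that $\theta$ is faithful. The use of uniformly bounded multipliers to carry an arbitrary element close to a fixed one, as in Section 4, goes back to the invariant subspace constructions of Enflo \cite{E} and Read \cite{R1}. The brackets are creation and annihilation operators of the usual Fock space kind, and the first step of Theorem \ref{faithful} is a form of the fact that measures on a countable compact space are atomic. The approximate identity built from the Volterra operator is standard. The new ingredient is the rule \eqref{child}, together with Lemmas \ref{rank} and \ref{bracket}.

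Later work on radicals of biduals includes White's papers \cite{W1,W2} on Beurling algebras. The second shows that the two Arens products can give different radicals for such an algebra, which cannot happen for an operator algebra.

Radical algebras with topologically irreducible \emph{modules} have been known since Read's quasinilpotent operator without invariant subspaces \cite{R1}. Such operators on Hilbert space have recently been announced in \cite{Q}; see also \cite{O} on hyperinvariant subspaces. Adjoining a topologically irreducible module to a radical algebra produces an infinite-dimensional minimal closed ideal (compare \cite[Theorem 5.20]{ST}), but that ideal has zero product. We use none of these results. In the opposite direction, a radical Banach algebra with a nonzero compact element is never topologically simple \cite[Theorem 5.19]{ST}, so $\cJ$ has no such elements.

Theorem \ref{main} has no commutative analogue, since a commutative operator algebra has a commutative bidual, whose radical contains every quasinilpotent element. Our method does not decide whether a commutative radical Banach algebra can be topologically simple. Nor do we know whether the properties in Theorems \ref{main} and \ref{unital} can all hold in a single algebra.

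\end{document}
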